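\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dg}{\mathsf{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Stable norms in intermediate degrees]{Polytopes and ellipsoids as stable norm balls of smooth metrics in intermediate degrees}
\author{Claude}
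\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which norms on the real homology $H_k(M;\R)$ of a closed oriented $n$-manifold are stable norms of smooth Riemannian metrics. For $2\le k\le n-3$ we show that all polyhedral norms and all Euclidean norms occur, with no rationality assumption and no restriction on the Betti number. The polyhedral statement is false for $k=1$ and $k=n-1$. As an application, for $2\le k\le n-3$ we find non-flat metrics on the $n$-torus which give every rational $k$-subtorus the same stable norm as a prescribed flat metric. In these degrees this answers a question of Marques, Neves and Sun. The minimizing cycles are carried by a lamination assembled from finitely many pieces according to the moves of a counter machine.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Realization Problem}
Let $M$ be a closed, connected, oriented $n$-manifold with a Riemannian metric $g$. The \emph{stable norm} of a class $\alpha\in H_k(M;\R)$ is
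\[
\|\alpha\|_g=\inf\Big\{\sum_i|r_i|\vol_g(\sigma_i)\ :\ \sum_i r_i\sigma_i\text{ is a real Lipschitz cycle representing }\alpha\Big\}.
\]
It is the homogenized form of the $k$-dimensional area. Its unit ball, the \emph{stable ball}, is a centrally symmetric convex body. The realization problem asks which bodies arise as $g$ varies.

In the extreme degrees the integer lattice imposes restrictions. Call a class \emph{totally irrational} if it lies in no proper rational subspace. For $k=n-1$, Auer and Bangert \cite{AB} proved that the stable norm is differentiable at every such class. For $k=1$ and $M=\T^n$, Burago, Ivanov and Kleiner \cite{BIK} proved that it is differentiable there along some $2$-plane through the class. In both cases a totally irrational class cannot be a vertex of the stable ball, once the Betti number is at least two.

We show that in intermediate degrees there is no restriction of this kind. By an ellipsoid we mean a solid one with nonempty interior.

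\begin{theorem}\label{t.main}
Let $M$ be a closed, connected, oriented $n$-manifold and let $2\le k\le n-3$. Suppose that $B\subset H_k(M;\R)$ is a centrally symmetric convex body which is the convex hull of finitely many points and finitely many ellipsoids. Then $B$ is the stable ball of a $C^\infty$ Riemannian metric on $M$.

In particular, every polyhedral norm and every Euclidean norm on $H_k(M;\R)$ is the stable norm of a smooth metric.
\end{theorem}

See Section \ref{s.networks} for the proof. The vertices of a polytope may all be totally irrational, and the Betti number may be arbitrarily large compared with $n$.

Some hypothesis on $B$ is necessary, as the second half of the next statement shows.

\begin{corollary}\label{c.dense}
In the setting of Theorem \ref{t.main}, suppose that $b_k(M)\ge2$. Then the stable norms of smooth metrics form a dense but meagre subset of the space of norms on $H_k(M;\R)$.
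\end{corollary}

\subsection{Flat Tori}
Let $g_0$ be a flat metric on $\T^n=\R^n/\Z^n$. Each rational $k$-plane $P$ defines a subtorus $T_P$, whose stable norm equals its area. For $1\le k\le n-2$, Marques, Neves and Sun \cite[Theorem 1.1]{MNS} proved that a metric $g$ which is smoothly close to $g_0$ and satisfies
\begin{equation}\label{e.tori}
\|T_P\|_g=\vol_{g_0}(T_P)\quad\text{for every rational $k$-plane }P
\end{equation}
is isometric to $g_0$. They left open whether the closeness assumption can be removed. In the range of Theorem \ref{t.main} it cannot.

\begin{corollary}\label{c.tori}
If $2\le k\le n-3$, then for every flat metric $g_0$ on $\T^n$ there is a smooth non-flat metric $g$ satisfying \eqref{e.tori}.
\end{corollary}

Both corollaries are proved in Section \ref{s.networks}.

\begin{remark}
The metric in Corollary \ref{c.tori} has a Euclidean stable norm on $\Lambda^k\R^n$. It matches $g_0$ on the simple $k$-vectors, as \eqref{e.tori} asks, but not on all classes.
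\end{remark}

\begin{remark}
We do not treat the degree $k=n-2$, which for $n\geq 4$ is the only one in which the polyhedral statement remains undecided. Codimension three is used twice: to let sheets cross in Lemma \ref{l.comass}, and to store the data of the machine in Section \ref{s.machine}.
\end{remark}

\subsection{Networks}
We describe the construction informally. Take finitely many closed $k$-manifolds in $M$, and replace each by a family of parallel copies indexed by a totally disconnected set. Join the copies by necks, following finitely many smooth maps between the index sets. A transverse measure on the resulting lamination defines a cycle. A calibration is specified by its flux through each neck.

When $k\ge2$, a connected piece can carry three or more necks. We can therefore attach two sheets of one family to each sheet of the next, which halves the transverse measure. Iterating produces the series $\sum 4^{-r}\dg_r$, which can represent any real class. A variant in which sheets of different kinds are paired produces the quadratic $t(1-t)$, and this gives the ellipsoids.

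The main difficulty is the smoothness of the metric. The fluxes vary from sheet to sheet, and their transverse derivatives must vanish to infinite order on the lamination. We arrange that the flux through a neck depends only on its type and on a counter $r$, and that it converges like $2^{-r}$. The counter is stored at the transverse position $1/(r+1)$, so exponentially small changes occur across gaps of polynomial size.

\subsection{Literature}
The stable norm was introduced by Federer \cite{Fe} and named by Gromov \cite[Chapter 4]{Gr}. Most work on realization concerns degree one, where the general problem is recorded as wide open in \cite[Remark 3.10]{AL}. Hedlund's example \cite{He} has an octahedral stable ball. Babenko and Balacheff \cite{BB} realized every symmetric polytope with vertices in rational directions when $k=1$ and $n\ge3$; see also \cite{Jo,JTY}. Examples in degree one which fail to be differentiable at a totally irrational class were given in \cite{BIK}. In codimension one, non-flat tori with the stable norm of a flat torus were found recently in \cite{MNS,Ng}.

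In intermediate degrees the closest result we know is due to Zhang \cite{Zh}. In codimension at least three he constructs metrics for which all minimizing cycles are combinations of a fixed basis of transverse submanifolds. The stable ball is then a cross-polytope with vertices in rational directions. Our passage from forms to a metric in Section \ref{s.metric} builds on his gluing method and on the work of Sullivan \cite{Su} and of Harvey and Lawson \cite{HL}. The new issue there is that the minimizers fill a lamination.

Two further ingredients are borrowed. Coding a tape by Cantor coordinates is as in Moore's generalized shifts \cite{Mo}. The expansion of $t(1-t)$ in iterates of the tent map is classical \cite{HY}. Repeated folding was used to approximate quadrics by Ben-Tal and Nemirovski \cite{BN} and by Yarotsky \cite{Ya}.

\subsection{Organization of the paper}
Section \ref{s.prelim} collects some facts about comass and flat functions. In Section \ref{s.networks} we define calibrated networks, state two propositions about them, and deduce the main results. Section \ref{s.metric} turns a calibrated network into a metric, and Section \ref{s.machine} constructs the networks. A lemma from differential topology is proved in Appendix \ref{s.thick}.

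\section{Preliminaries}\label{s.prelim}

From now on $M$ and $k$ are as in Theorem \ref{t.main}, and $q=n-k\ge3$. We write $H=H_k(M;\R)$, and $H_\Q$ for the set of rational classes. We fix a centrally symmetric convex body $B\subset H$, with norm $\|\cdot\|_B$ and polar $B^\circ\subset H^k_{\mathrm{dR}}(M)$.

\subsection{Currents and Calibrations}
The \emph{comass} of a $k$-form at a point is its largest value on a unit simple $k$-vector. The stable norm of a class equals the least mass of a closed current representing it; see \cite{Fe} or \cite[Section 2]{AB}. Hence $B$ is the stable ball of $g$ if the following two conditions hold.
\begin{itemize}
\item[(C1)] Every $\beta\in B^\circ$ is represented by a closed form of comass at most one.
\item[(C2)] $B$ is the convex hull of a set of classes, each represented by a closed current of mass at most one.
\end{itemize}
Indeed, (C1) gives $\|\cdot\|_g\ge\|\cdot\|_B$ and (C2) gives the reverse inequality.

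\subsection{Flat Errors}
A family $(F_\beta)$ of functions or forms is \emph{uniformly flat} along a compact set $K$ if it is uniformly bounded and, for every $j$, there is a $C_j$ independent of $\beta$ with $|F_\beta|\le C_j\dist(\cdot,K)^j$. No regularity is required.

\begin{lemma}\label{l.flat}
If $(F_\beta)$ is uniformly flat along $K\subset M$, then there is a smooth function $\rho$ which vanishes on $K$ and satisfies $\rho\ge|F_\beta|$ for all $\beta$.
\end{lemma}

\begin{proof}
Choose smooth $\chi_i:M\to[0,1]$ equal to $1$ where $\dist(\cdot,K)\ge2^{-i}$, equal to $0$ on $K$, and with $|\nabla^j\chi_i|\le C_j2^{ij}$. Let $m_0=\sup|F_\beta|$. For $i\geq1$, let $m_i$ be the supremum of the $|F_\beta|$ over $\{\dist(\cdot,K)\le2^{1-i}\}$. The $m_i$ decay faster than every power of $2^{-i}$, so $\rho=\sum_{i\ge0} m_i\chi_i$ converges in $C^\infty$. It has the stated properties.
\end{proof}

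\subsection{Crossing Planes}
Let $N_1,\dots,N_s\subset\R^n$ be mutually orthogonal $q$-planes. Fix an orthonormal coframe $(e^a)$ which contains a coframe of each $N_i$. Write $\vol_i$ for a unit volume form of $N_i^\perp$, and $|\tau|_1$ for the sum of the absolute values of the coefficients of a form $\tau$.

\begin{lemma}\label{l.comass}
Suppose that every monomial of the $k$-form $\tau_i$ has at most one factor from $N_i$. Then $\sum_i(c_i\vol_i+\tau_i)$ has comass at most $\max_i(|c_i|+q|\tau_i|_1)$.
\end{lemma}

\begin{proof}
The Hodge star preserves comass, so we evaluate the dual $q$-form on an oriented $q$-plane $\Xi$. Let $qt_i$ be the sum of $|e^a|_\Xi|^2$ over the covectors from $N_i$. Then $\sum t_i\le1$. By Hadamard's inequality and the arithmetic--geometric mean inequality, $|{*\vol_i}(\Xi)|\le t_i^{q/2}\le t_i$. Each monomial of $*\tau_i$ has at least $q-1\ge2$ factors from $N_i$. By Hadamard's inequality again, its value on $\Xi$ is at most $qt_i$ in absolute value. Now sum over $i$.
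\end{proof}

\section{Calibrated networks and the proofs of the main results}\label{s.networks}

We separate the geometry from the explicit construction by means of a combinatorial object which records how the sheets are joined.

\subsection{Abstract framework}

\begin{definition}\label{d.network}
A \emph{network} is a finite directed graph, possibly with loops and multiple edges, together with the following data.
\begin{itemize}
\item[(i)] Each vertex $v$ has a \emph{charge} $(a_v,c_v)\in H_\Q\times(0,\infty)$ and a compact, totally disconnected set $C_v\subset\R^3$.
\item[(ii)] Each edge $e$ from $v$ to $v'$ has a closed box $D_e\subset\R^3$ and an orientation-preserving smooth embedding $\varphi_e:D_e\to\R^3$. The set $C_e=C_v\cap D_e$ lies in the interior of $D_e$, and $\varphi_e(C_e)=C_{v'}\cap\varphi_e(D_e)$.
\end{itemize}
A \emph{node} is a pair $(v,x)$ with $x\in C_v$. An \emph{invariant measure} $\mu$ is a family of finite positive measures $\mu_v$ on $C_v$ such that each $\varphi_e$ carries $\mu_v|_{C_e}$ to $\mu_{v'}|_{\varphi_e(C_e)}$. Its \emph{total charge} is
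\[
(a(\mu),c(\mu))=\sum_v\mu_v(C_v)\,(a_v,c_v).
\]
\end{definition}

A node will become a piece of a leaf, with homology class $a_v$ and area $c_v$. A \emph{flux} is a family of smooth functions $\eta_e:D_e\to\R$. Its divergence at a node is
\[
\dv\eta(v,x)=\sum_{\substack{e\text{ from }v\\ x\in D_e}}\eta_e(x)-\sum_{\substack{e\text{ to }v\\ x\in\varphi_e(D_e)}}\eta_e(\varphi_e^{-1}(x)).
\]
By (ii), the sets of edges in these sums are locally constant in $x\in C_v$.

\begin{definition}\label{d.calibrated}
A network is \emph{$B$-calibrated} if for each $\beta\in B^\circ$ there are a flux $\eta^\beta$ and numbers $\lambda^\beta_v\in[-1,1]$, equal at the two ends of every edge, with the following properties.
\begin{itemize}
\item[(i)] The $\eta^\beta_e$ are uniformly bounded, and the $d\eta_e^\beta$ are uniformly flat along $C_e$.
\item[(ii)] At every node the \emph{slack}
\[
s^\beta(v,x)=\langle\beta,a_v\rangle-\lambda_v^\beta c_v+\dv\eta^\beta(v,x)
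\]
satisfies $|\lambda^\beta_v+2s^\beta(v,x)/c_v|\le1$.
\end{itemize}
\end{definition}

A finite disjoint union of $B$-calibrated networks is $B$-calibrated. The two main technical results are as follows.

\begin{proposition}\label{p.metric}
Given a $B$-calibrated network, there is a smooth metric on $M$ which satisfies \textup{(C1)} and for which, for every invariant measure $\mu$, the class $a(\mu)$ is represented by a closed current of mass at most $c(\mu)$.
\end{proposition}

On $H\times\R$ we use the norm $\|(a,c)\|=\|a\|_B+|c|$.

\begin{proposition}\label{p.machine}
Let $m\ge0$, let $Y_0,\dots,Y_m\in H\times\R$ and $Y\in H_\Q\times\R$, and set
\[
Z(t)=(A(t),c(t))=Y_0+\sum_{i=1}^mt_iY_i+|t|^2Y,\qquad t\in[0,1]^m.
\]
Suppose that $c(t)\ge5$ and $A(t)/c(t)\in B$ for all $t$, and that
\begin{equation}\label{e.small}
\sum_{i=1}^m\|Y_i\|+2m\|Y\|\le\tfrac12 .
\end{equation}
Then there is a $B$-calibrated network which has, for every $t$, an invariant measure of total charge $Z(t)$.
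\end{proposition}

They are proved in Sections \ref{s.metric} and \ref{s.machine}, respectively.

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{t.main}]
We may assume $H\ne0$. Call the set $\{A(t)/c(t):t\in[0,1]^m\}$ a \emph{patch} if $Z$ satisfies the hypotheses of Proposition \ref{p.machine}. A single point $\alpha\in B$ is a patch: take $m=0$ and $Y_0=(5\alpha,5)$.

Next let $\mathcal E=\{z+Gu:|u|\le1\}\subset B$ be an ellipsoid, where $G:\R^{m+1}\to H$ is a linear isomorphism, and let $\alpha\in\partial\mathcal E$. Some line spanned by a rational class meets the interior of $\mathcal E$. So there is a unit vector $p$ such that $z+Gp$ differs from $\alpha$ and is a real multiple of a rational class. For $\xi\in p^\perp$ put
\[
\Pi(\xi)=(z-Gp+2G\xi,\,1)+|\xi|^2(z+Gp,\,1).
\]
The first component of $\Pi(\xi)$, divided by the second, is the stereographic parametrization of $\partial\mathcal E\setminus\{z+Gp\}$. Let $\xi_0$ correspond to $\alpha$, let $(e_i)$ be an orthonormal basis of $p^\perp$, and set
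\[
Z(t)=5\,\Pi\Big(\xi_0+\delta\sum_i(t_i-\tfrac12)e_i\Big).
\]
Then $c(t)\ge5$, $Y_i=O(\delta)$ for $i\ge1$, and $Y=5\delta^2(z+Gp,1)$. There are arbitrarily small $\delta>0$ for which $Y\in H_\Q\times\R$. Hence some patch is a neighborhood of $\alpha$ in $\partial\mathcal E$.

By compactness, $B$ is the convex hull of finitely many patches. Apply Proposition \ref{p.metric} to the disjoint union of the networks given by Proposition \ref{p.machine}. The resulting metric satisfies (C1). Every point of every patch is represented by a closed current of mass at most one, so (C2) holds as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.dense}]
Density holds because polyhedral norms are dense. For meagreness, let $b=b_k(M)$, fix a reference metric $\bar g$, and fix an integer $r>2n/(b-1)$. Let $\mathcal G_j$ be the set of smooth metrics with $g\ge\bar g/j$ and $\|g\|_{C^r}\le j$. By \cite{KT}, $\mathcal G_j$ is covered by $\exp(C\ep^{-n/r})$ balls of radius $\ep$ in $C^0$. The stable norm is a Lipschitz function of $g\in\mathcal G_j$ in $C^0$, so the closure of the set of stable norms of $\mathcal G_j$ obeys the same bound.

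On the other hand, every nonempty open set of norms contains $\exp(c\ep^{-(b-1)/2})$ norms which are $\ep$-separated. To see this, start from a smooth uniformly convex unit ball, choose $c\ep^{-(b-1)/2}$ disjoint antipodal pairs of caps of height $C\ep$, and cut off an arbitrary subfamily. Thus each $\mathcal G_j$ gives a nowhere dense set of norms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.tori}]
Identify $H_k(\T^n;\R)$ with $\Lambda^k\R^n$, with the Euclidean norm induced by $g_0$. The class of $T_P$ is the wedge product of a basis of $P\cap\Z^n$, and its Euclidean norm is $\vol_{g_0}(T_P)$. Theorem \ref{t.main} gives a metric $g$ with this norm as its stable norm, so \eqref{e.tori} holds.

The stable ball of a flat torus is not strictly convex in degree $k$. Indeed, in orthonormal coordinates the form
\[
(dx_1\wedge dx_2+dx_3\wedge dx_4)\wedge dx_5\wedge\dots\wedge dx_{k+2}
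\]
has comass one by Wirtinger's inequality, and it calibrates two different coordinate planes. Hence $g$ is not flat.
\end{proof}

\section{From a calibrated network to a smooth metric}\label{s.metric}

In this section we prove Proposition \ref{p.metric}. We first realize the network as a lamination $\Lambda$ immersed in $M$. We then build closed forms near $\Lambda$ from the fluxes, and choose the metric last.

If $q>3$, we replace $C_v$ by $C_v\times\{0\}\subset\R^q$ and $D_e$ by $D_e\times[-1,1]^{q-3}$. The maps $\varphi_e$ act trivially on the new variables, and the fluxes do not depend on them.

\subsection{Thick nodes}
On a product $\Sigma\times\R^q$, let $E$ and $N$ denote the distributions tangent to the first and second factors. A \emph{multiple point} of a map is a point which shares its image with another point.

\begin{lemma}\label{l.thick}
Let $(a_v)$ be a finite family in $H_\Q$. After multiplying all $a_v$ by one positive integer, we can find
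\begin{itemize}
\item closed, connected, oriented $k$-manifolds $\Sigma_v$, with closed discs $\Delta_v'\subset\Delta_v\subset\Sigma_v$;
\item nonnegative $k$-forms $\nu_v$ of integral one, supported in the interior of $\Delta_v$;
\item an orientation-preserving local diffeomorphism $f:\Sigma\times\R^q\to M$, where $\Sigma=\bigsqcup\Sigma_v$, and a connected open set $O\subset M$;
\item closed forms $\omega^0_\beta$ representing $\beta\in H^k_{\mathrm{dR}}(M)$, depending linearly on $\beta$;
\end{itemize}
such that the following hold.
\begin{itemize}
\item[(a)] If $f(p)=f(p')$ and $p\ne p'$, then $df(N_p)\subset df(E_{p'})$. No multiple point lies in $\bigcup\Delta_v\times\R^q$.
\item[(b)] $\bigcup\Delta'_v\times\R^q\subset f^{-1}(O)\subset\bigcup\Delta_v\times\R^q$, and each $\nu_v$ vanishes on $f^{-1}(O)$.
\item[(c)] $\omega^0_\beta=0$ on $O$, and $f^*\omega^0_\beta=\langle\beta,a_v\rangle\nu_v$ on $\Sigma_v\times\R^q$.
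\end{itemize}
\end{lemma}

The proof is in Appendix \ref{s.thick}. Multiplying all charges and fluxes by a common positive integer changes neither the hypothesis nor the conclusion of Proposition \ref{p.metric}. So we may apply the lemma to the classes of our network.

Let $\widetilde X$ be the manifold obtained by gluing $O$ to $\Sigma\times\R^q$ along $f^{-1}(O)$. Then $f$ extends to a local diffeomorphism $\widetilde X\to M$, all of whose multiple points lie in $\bigcup(\Sigma_v\setminus\Delta_v)\times\R^q$. Set $\Lambda_0=\bigcup\Sigma_v\times C_v$.

\subsection{Necks}
For each edge $e$ from $v$ to $v'$, choose closed discs $\Delta_e^-$ and $\Delta_e^+$ in the interiors of $\Delta'_v$ and $\Delta'_{v'}$. Choose all these discs pairwise disjoint. We will join the boxes
\[
U_e^-=\Delta_e^-\times D_e,\qquad U_e^+=\Delta_e^+\times\varphi_e(D_e),
\]
which lie in $O$.

After an affine change of variables, write $D_e=[1,2]\times D'$ and $x=(x_1,x')$. Let $\mathbb D$ be the closed unit disc in $\R^k$, and let $W=\mathbb D\times[-2,2]\times D'$. Choose diffeomorphisms $\kappa^\pm:\mathbb D\to\Delta^\pm_e$, with $\kappa^-$ preserving and $\kappa^+$ reversing orientation. The maps
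\[
(u,x_1,x')\mapsto(\kappa^-(u),x),\qquad (u,-x_1,x')\mapsto(\kappa^+(u),\varphi_e(x)),\qquad x\in D_e,
\]
send the two ends of $W$ onto $U_e^-$ and $U_e^+$. Both preserve orientation.

The inner faces of these ends do not meet $\Lambda_0$. Moreover, $\Lambda_0\cap O$ is closed in $O$ and has topological dimension at most $k\le n-2$. Such a set cannot disconnect a connected $n$-manifold \cite[Theorem IV 4 and its corollaries]{HW}. So we can join the two inner faces by an arc in $O$ which avoids $\Lambda_0$ and all the boxes, and we can take the arcs for different edges disjoint. Attaching a thin $1$-handle along the arc extends the two maps above to an embedding of $W$ into $O$. These embedded copies of $W$ are disjoint, and each meets $\Lambda_0$ only in its two ends.

Fix an embedding $\gamma=(\gamma_1,\gamma_2):[-1,1]\times[1,2]\to(0,1]\times[-2,2]$ such that $\gamma_1<1$ for $|t|<1$ and $\gamma(t,x_1)=(|t|,\pm x_1)$ near $t=\pm1$. This is a family of nested U-shaped curves. The map
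\[
[-1,1]\times S^{k-1}\times D_e\to W,\qquad(t,\vartheta,x)\mapsto(\gamma_1(t,x_1)\vartheta,\ \gamma_2(t,x_1),\ x')
\]
is an embedding. For fixed $x$, its image is a \emph{neck} joining $\partial\Delta_e^-\times\{x\}$ to $\partial\Delta_e^+\times\{\varphi_e(x)\}$. The form $dt\wedge d\vartheta$, where $d\vartheta$ is the volume form of the sphere, orients the neck compatibly with $\Sigma_v$ and $\Sigma_{v'}$. For every $e$ and every $x\in C_e$, we remove the two open discs from $\Lambda_0$ and insert the neck. The result is a compact set $\Lambda\subset\widetilde X$.

Cut each neck along its middle sphere $\{t=0\}$. This divides $\Lambda$ into \emph{blocks} $S_{v,x}$, one for each node. The block $S_{v,x}$ is $\Sigma_v$ with a half-neck for each edge present at $x$, and it is connected because $k\ge2$. Its shape is locally constant in $x\in C_v$.

A neighborhood of a block has product coordinates $(p,x)$, and the changes of coordinates across the middle spheres have the form $(p,x)\mapsto(p,\varphi_e(x))$. So the splitting $E\oplus N$ is defined on a neighborhood $X$ of $\Lambda$. At multiple points it agrees with the original splitting. The forms below are given by formulas near each block, and we shrink $X$ as needed.

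\subsection{Closed forms near the lamination}
On each of the finitely many shapes of block over $v$, choose a positive volume form $\Omega$ such that
\[
\int\Omega=c_v,\qquad\Omega\ge\tfrac12c_v\nu_v,\qquad\Omega=dt\wedge d\vartheta\ \text{ near the middle spheres}.
\]
The block is connected and $\Omega-c_v\nu_v$ has integral zero. Hence $\Omega-c_v\nu_v=d\xi$ for a form $\xi$ equal to $t\,d\vartheta$ near the middle spheres. Pulling back by the product coordinates gives smooth forms $\Omega$ and $\xi$ on $X$.

For an edge $e$ from $v$ to $v'$, remove all the discs $\Delta^\pm_{e'}$ from the interiors of $\Delta_v$ and $\Delta_{v'}$, and join the two remainders by the neck of $e$. If $v=v'$, use two separate copies. This gives a connected open $k$-manifold, on which $\nu_v-\nu_{v'}=d\sigma_e$ for a compactly supported form $\sigma_e$.

We regard $\eta_e^\beta\sigma_e$ as a form on $X$. It equals $\eta_e^\beta(x)\sigma_e$ near the two blocks joined by the neck over $x\in C_e$, and it is zero elsewhere. Contributions to the same block are added. Since $\lambda^\beta$ is locally constant on $X$, we may set
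\[
\zeta_\beta=\lambda^\beta\xi+\sum_e\eta_e^\beta\sigma_e .
\]
These forms are uniformly bounded, and their contraction with any vector of $N$ vanishes. By Lemma \ref{l.thick}(c), near a block over $v$ we have
\[
f^*\omega_\beta^0+d\zeta_\beta=\lambda^\beta\Omega+s^\beta(v,x)\,\nu_v+\sum_ed\eta^\beta_e\wedge\sigma_e ,
\]
where the formula for the slack is now also used for $x$ near $C_v$.

Let $x_0$ be a point of $C_v$ nearest to $x$, and put $h_\beta=\lambda^\beta+s^\beta(v,x_0)\nu_v/\Omega$. Since $0\le\nu_v/\Omega\le2/c_v$, Definition \ref{d.calibrated}(ii) gives $|h_\beta|\le1$. By Definition \ref{d.calibrated}(i), both $s^\beta(v,x)-s^\beta(v,x_0)$ and the terms $d\eta_e^\beta\wedge\sigma_e$ are uniformly flat. Therefore
\begin{equation}\label{e.local}
f^*\omega^0_\beta+d\zeta_\beta=h_\beta\Omega+F_\beta,\qquad|h_\beta|\le1,\qquad F_\beta\text{ uniformly flat along }\Lambda.
\end{equation}
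The forms $\nu_v$ and $\sigma_e$ are supported away from the multiple points. So $f^*\omega^0_\beta$ and $F_\beta$ both vanish at every multiple point.

\subsection{Choice of the metric}
Fix a compact neighborhood $X_1\subset X$ of $\Lambda$. Fix cutoff functions $\chi_0,\chi,\chi_1$ with values in $[0,1]$, supported in the interior of $X_1$. We require that $\chi_0=1$ near $\Lambda$, that $\chi=1$ near $\supp\chi_0$, and that $\chi_1=1$ on $\supp\chi$. Write $f_*$ for summation over preimages in $X$, and set
\[
\omega_\beta=\omega^0_\beta+d\,f_*(\chi\zeta_\beta),\qquad\Psi_\beta=f_*(\chi h_\beta\Omega+d\chi\wedge\zeta_\beta).
\]
The form $\omega_\beta$ is smooth and represents $\beta$.

We claim that the differences
\begin{equation}\label{e.error}
\omega_\beta-\Psi_\beta=\omega^0_\beta+f_*\big(\chi\,(d\zeta_\beta-h_\beta\Omega)\big)
\end{equation}
are uniformly flat along $f(\Lambda)$. They are uniformly bounded by \eqref{e.local}. A point close to $f(\Lambda)$ is of the form $f(p)$, where $\chi(p)=1$ and $\dist(p,\Lambda)\le C\dist(f(p),f(\Lambda))$. If $p$ is its only preimage in $X$, then \eqref{e.error} equals $F_\beta(p)$. Otherwise all of its preimages are multiple points, and \eqref{e.error} vanishes. This proves the claim.

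It remains to control $\Psi_\beta$. Suppose that $p_1,\dots,p_s$ are the preimages in $X_1$ of a point of $M$. Let $E_i$ and $N_i$ be the corresponding planes, transported by $df$. By Lemma \ref{l.thick}(a),
\[
TM=N_1\oplus\dots\oplus N_s\oplus\bigcap_iE_i
\]
at this point, and the splitting extends smoothly to nearby points. So locally there are metrics with $N_i\perp E_i$ for all $i$. This condition is convex, so a partition of unity gives a metric $\bar g$ on $M$ which satisfies it at all points of $X_1$. After scaling $\bar g$, we may assume $|\Omega|_{\bar g}\ge1$ on $X_1$.

For a large constant $K$, let
\[
u=\chi_1\Big(\tfrac1q\log|\Omega|_{\bar g}+K(1-\chi_0)\Big)\ge0,\qquad u_i=u(p_i).
\]
Define $\hat g$ from $\bar g$ as follows. Multiply lengths in each $N_i$ by $e^{-u_i}$, and then multiply all lengths by $\exp(\frac qk\sum_iu_i)$. The metric $\hat g$ is smooth, since $u$ is supported in the interior of $X_1$, and it still satisfies $N_i\perp E_i$.

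Consider a monomial $k$-form with $m_i$ factors from $N_i$. Passing from $\bar g$ to $\hat g$ multiplies its norm by $\exp(-\sum_i(q-m_i)u_i)$. For $\Omega(p_i)$ we have $m_i=0$ and $m_j=q$ for $j\neq i$. Hence
\begin{equation}\label{e.unit}
|\Omega|_{\hat g}=e^{-qK(1-\chi_0)}\quad\text{on }\supp\chi .
\end{equation}
Each monomial of $(d\chi\wedge\zeta_\beta)(p_i)$ has $m_i\le1$, and $u\ge K$ on $\supp d\chi$. So this form has $\hat g$-norm at most $Ce^{-(q-1)K}$, with $C$ independent of $\beta$ and $K$. By Lemma \ref{l.comass}, the comass of $\Psi_\beta$ is at most
\[
\max\big\{1,\ e^{-qK}+C'e^{-(q-1)K}\big\}.
\]
Fix $K$ so large that this equals $1$.

\begin{proof}[Proof of Proposition \ref{p.metric}]
By Lemma \ref{l.flat}, there is a smooth function $\rho$ which vanishes on $f(\Lambda)$ and bounds the $\hat g$-norm of \eqref{e.error} for all $\beta\in B^\circ$. Then $\omega_\beta$ has $\hat g$-comass at most $1+\rho$. So the metric $g=(1+\rho)^{2/k}\hat g$ satisfies (C1).

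On $\Lambda$ we have $N\perp E$ and, by \eqref{e.unit}, $|\Omega|_g=1$. Hence the block $S_{v,x}$ has area $c_v$. Given an invariant measure $\mu$, consider the current
\[
\mathcal T(\omega)=\sum_v\int_{C_v}\Big(\int_{S_{v,x}}f^*\omega\Big)\,d\mu_v(x).
\]
Its mass is at most $c(\mu)$. The boundary of a block consists of middle spheres. Each middle sphere occurs twice with opposite orientations, and these contributions cancel because $\mu$ is invariant. So $\mathcal T$ is closed. Finally, Lemma \ref{l.thick}(c) gives $\mathcal T(\omega_\beta^0)=\langle\beta,a(\mu)\rangle$ for all $\beta$. Thus $\mathcal T$ represents $a(\mu)$.
\end{proof}

\section{Construction of the networks}\label{s.machine}

We now prove Proposition \ref{p.machine}. The nodes will be the configurations of a machine with finitely many states, one counter, and a tape. Every move forgets one bit of the tape, and so halves the measure. The machine counts up to some $r$, reads a label, and counts back down to zero. The label therefore enters the total charge with weight $4^{-r}$.

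Let $\one=(0,1)\in H\times\R$ and $\Theta=\{0,1\}^m$. For $\theta\in\Theta$ write $|\theta|=\sum\theta_i$. Let $T(a)=2\min\{a,1-a\}$ be the tent map, acting coordinatewise on $[0,1]^m$. Iterating the identity $a(1-a)=\frac14Ta+\frac14Ta\,(1-Ta)$ gives
\begin{equation}\label{e.tent}
a(1-a)=\sum_{r\ge1}4^{-r}T^ra .
\end{equation}

\medskip
\noindent\textbf{Step 1: Tapes.}
For each $\theta\in\Theta$, write
\[
A(\theta)=\sum_{r\ge1}4^{-r}\dg_r^\theta ,
\]
where the digits $\dg_r^\theta$ belong to a finite set of integer classes. To obtain such an expansion, repeatedly multiply the remainder by $4$ and subtract a nearest lattice point. Put $\dg_r=(\dg_r^\theta)_{\theta\in\Theta}$ and $\dg_0=0$.

A \emph{tape} is a sequence of symbols $S_j=(\dg_j,\ep_j,\gamma_j,h_j,\theta_j)$, $j\ge0$. Here $\dg_j$ is as above, $\ep_j,\gamma_j\in\{0,1\}$, and $h_j,\theta_j\in\Theta$. The only constraint is
\begin{equation}\label{e.rule}
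\theta_{j,i}=\begin{cases}\gamma_j&\text{if }\theta_{j+1,i}=1,\\ h_{j,i}&\text{if }\theta_{j+1,i}=0.\end{cases}
\end{equation}
The alphabet of symbols is finite.

For each $t\in[0,1]^m$ there is a probability measure $\mathbb P_t$ on tapes with the following properties:
\begin{itemize}
\item $h_{j,i}=0$ if $T^jt_i\le\frac12$, and $h_{j,i}=1$ otherwise;
\item each $\ep_j$ is a fair bit, independent of all other entries;
\item each $\gamma_j$ is a fair bit, independent of $(S_{j+1},S_{j+2},\dots)$;
\item $\E\,\theta_j=T^jt$ for all $j$.
\end{itemize}
Indeed, with this choice of $h_j$ and an independent fair bit $\gamma_j$, rule \eqref{e.rule} turns $\E\,\theta_{j+1}=T^{j+1}t$ into $\E\,\theta_j=T^jt$. So we may start at a level $J$ with the correct mean, apply the rule downwards, and take a weak limit point as $J\to\infty$.

\medskip
\noindent\textbf{Step 2: The machine.}
A \emph{label} is an element of $H_\Q\times\R$ of the form $(\dg_r^\theta,0)$ or $-|\theta|Y$. There are finitely many labels. The \emph{states}, indexed by $\theta\in\Theta$ and by labels $\ell$, have the following charges:
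\[
I^\theta:\ (c(\theta)-4)\one,\qquad P^\theta,\ Q,\ R^\ell:\ \one,\qquad L^\ell:\ 2\cdot\one+\ell .
\]
By $c\ge5$ and \eqref{e.small}, the second component of each charge is at least $1$.

A \emph{configuration} consists of a state, a counter $r\ge0$, a \emph{history} of some length $j$, and the unread part $(S_j,S_{j+1},\dots)$ of a tape. An \emph{initial} configuration has state $I^{\theta_0}$, counter $0$ and empty history. There are five moves.
\[
\begin{array}{c|l|l|c|l}
\text{move}&\text{old state}&\text{new state}&\text{counter}&\text{erased entries}\\ \hline
1&I^\theta\text{ or }P^\theta&P^\theta&+1&\ep_j\\
2&I^\theta\text{ or }Q&Q&+1&\gamma_j,\ \theta_j\\
3&P^\theta&R^\ell,\ \ \ell=(\dg_j^\theta,0)&-1&\ep_j\\
4&Q&R^\ell,\ \ \ell=-|\theta_j|Y&-1&\ep_j\\
5&R^\ell&R^\ell&-1&\ep_j
\end{array}
\]
When the new counter is $0$, the new state $R^\ell$ is replaced by $L^\ell$. No move starts from $L^\ell$.

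Every move removes $S_j$ from the tape and appends a \emph{record} to the history. The record lists the number of the move, the old state, the \emph{class} of the old counter ($0$, $1$ or $\ge2$), and the entries of $S_j$ which are not erased. For move 2, the state $I^\theta$ is recorded simply as $I$. There are finitely many possible records. The \emph{erased bit} is $\gamma_j$ for move 2 and $\ep_j$ for the other moves.

Call a configuration \emph{reachable} if it can be obtained from an initial one by moves. In the states $P^\theta$ and $Q$, a reachable configuration has $r=j$. We need the following property.
\begin{itemize}
\item[$(*)$] A reachable configuration which is not initial has exactly two reachable predecessors, one for each value of the erased bit.
\end{itemize}
Uniqueness holds because the last record, the erased bit and \eqref{e.rule} determine the predecessor. For existence, start from any tape which leads to the given configuration. If the erased bit is $\ep_j$, changing it affects nothing else. If it is $\gamma_j$, then every move so far has been move 2. We change $\gamma_j$ and recompute $\theta_j,\dots,\theta_0$ by \eqref{e.rule}. None of the altered entries appears in the history, so the same moves lead to the same configuration.

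\medskip
\noindent\textbf{Step 3: Coordinates.}
For each symbol $S$, choose an increasing affine map $\psi_S:[0,1]\to(0,1)$, so that the images are disjoint. Do the same for the records $\varkappa$, with maps $\psi'_\varkappa$ whose images also avoid $\frac12$. A configuration with history $\varkappa_1,\dots,\varkappa_j$ is assigned the point $(x,y,z)\in\R^3$ given by
\[
x=\lim_{p\to\infty}\psi_{S_j}\circ\dots\circ\psi_{S_{j+p}}(0),\qquad y=\frac1{r+1},\qquad z=\psi'_{\varkappa_j}\circ\dots\circ\psi'_{\varkappa_1}(\tfrac12).
\]
This point and the state together determine the configuration.

The vertices of the network are the states. We let $C_v$ be the closure of the set of points assigned to reachable configurations in state $v$. It is compact and totally disconnected, and its $y$-coordinates lie in $\mathcal Y=\{0,1,\frac12,\frac13,\dots\}$.

There is one edge $e$ for each combination of old state, move number, counter class, $S_j$ and $S_{j+1}$ which occurs in a move from a reachable configuration. These data determine the new state and the record $\varkappa$. Let $J$ be $[0.9,1.1]$, $[0.4,0.6]$ or $[-0.1,0.35]$, according as the counter class is $0$, $1$ or $\ge2$. Set
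\[
D_e=\psi_{S_j}\psi_{S_{j+1}}([0,1])\times J\times[0,1],\qquad
\varphi_e(x,y,z)=\Big(\psi_{S_j}^{-1}(x),\ \frac y{1\pm y},\ \psi'_\varkappa(z)\Big),
\]
where the sign is that of the change in the counter. Then $\varphi_e$ is an orientation-preserving embedding, and it implements the move.

All $\psi_S$ and $\psi'_\varkappa$ take values in $(0,1)$, and $\partial J$ misses $\mathcal Y$. So $C_e$ lies in the interior of $D_e$. Now take a reachable configuration in the new state whose first unread symbol is $S_{j+1}$ and whose last record is $\varkappa$. By $(*)$, it lies in $\varphi_e(C_e)$. Every point of $C_{v'}\cap\varphi_e(D_e)$ is a limit of such configurations. Hence Definition \ref{d.network}(ii) holds.

A reachable configuration has one outgoing edge for each available move. Unless it is initial, it has exactly two incoming edges.

\medskip
\noindent\textbf{Step 4: Invariant measures.}
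The possible sequences of moves, or \emph{routes}, do not depend on the tape. They are the empty route and
\[
1^r,\qquad 2^r,\qquad 1^r\,3\,5^i,\qquad 2^r\,4\,5^i\qquad(r\ge1,\ 0\le i\le r-1),
\]
where exponents denote repetition. Fix $t$. For a route of length $j$, push $\mathbb P_t$ forward by following the route, and multiply the result by $2^{-j}$. Let $\mu$ be the sum of these measures.

Under $\mathbb P_t$, the bit erased by a move is fair and independent of the resulting configuration. So if we restrict the measure of a route to one value of that bit and apply the move, we obtain the measure of the extended route. This says that $\mu$ is invariant.

For fixed $r$, the routes beginning with exactly $r$ moves of type 1 have weights $2^{-r},2^{-r-1},\dots,2^{-2r}$. Their contribution to the total charge is
\[
2^{1-r}\one+4^{-r}\,\E\,(\dg_r^{\theta_0},0).
\]
In the same way, the routes beginning with exactly $r$ moves of type 2 contribute $2^{1-r}\one-4^{-r}\,\E|\theta_r|\,Y$. In particular $\mu$ is finite. Adding the empty route and using \eqref{e.tent}, we find that the total charge is
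\[
\E\,Z(\theta_0)-\sum_it_i(1-t_i)\,Y=Y_0+\sum_it_i(Y_i+Y)-\sum_it_i(1-t_i)\,Y=Z(t).
\]

\medskip
\noindent\textbf{Step 5: Fluxes.}
Fix $\beta\in B^\circ$. Let $\lambda\in[0,1]$ be the maximum of $|\langle\beta,A(t)\rangle|/c(t)$, attained at $t=\tau$. The conditions of Definition \ref{d.calibrated} are unchanged when $(\beta,\lambda,\eta)$ is replaced by its negative. So we may assume that $\langle\beta,A(\tau)\rangle=\lambda c(\tau)$. We take $\lambda_v^\beta=\lambda$ for all $v$, and define
\[
\hat\beta(a,c)=\langle\beta,a\rangle-\lambda c,\qquad\Phi=\hat\beta\circ Z,\qquad w=-\hat\beta(Y),\qquad w_+=\max\{w,0\}.
\]
Then $|\hat\beta(\cdot)|\le\|\cdot\|$, and $\Phi\le0=\Phi(\tau)$ on $[0,1]^m$. Write $\tau_r=T^r\tau$.

To a move which starts with counter $r$ we assign the flux
\[
\begin{cases}
\hat\beta\Big(2\cdot\one+2^r\sum_{p>r}4^{-p}(\dg_p^\theta,0)\Big)&\text{for move 1},\\[4pt]
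\hat\beta(2\cdot\one)+2^{-r}w_+\,|\tau_r-\theta_j|^2&\text{for move 2},\\[4pt]
\hat\beta(\one+2^{-r}\ell)&\text{for moves 3, 4, 5}.
\end{cases}
\]
For a given edge $e$ this is a number $\eta_{e,r}$ depending only on $r$ and $\beta$. Moreover $\eta_{e,r}=\eta_{e,\infty}+O(2^{-r})$, uniformly in $\beta$.

Choose bump functions $\chi_r(y)$ with disjoint supports, with $\chi_r=1$ within distance $c_0(r+1)^{-2}$ of $1/(r+1)$, and with $|\chi_r^{(j)}|\le C_j(r+1)^{2j}$. Set
\[
\eta_e(x,y,z)=\eta_{e,\infty}+\sum_r(\eta_{e,r}-\eta_{e,\infty})\chi_r(y).
\]
This function is smooth, and it takes the value $\eta_{e,r}$ at counter $r$. On the support of $\chi_r'$ we have $|d\eta_e|\le C(r+1)^22^{-r}$ and $\dist(y,\mathcal Y)\ge c_1(r+1)^{-2}$. So the $d\eta_e$ are uniformly flat along $C_e$, and Definition \ref{d.calibrated}(i) holds.

\medskip
\noindent\textbf{Step 6: The slack.}
We show that the slack lies in $[-\frac12,0]$ at every reachable configuration. By continuity it then does so at every node. Since $c_v\ge1$ and $\lambda\in[0,1]$, this gives Definition \ref{d.calibrated}(ii).

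The slack is $\hat\beta$ of the charge, plus the outgoing fluxes, minus the two incoming fluxes. In the states $L^\ell$ and $R^\ell$ it is $\hat\beta$ of, respectively,
\[
(2\cdot\one+\ell)-2(\one+\tfrac12\ell)=0,\qquad\one+(\one+2^{-r}\ell)-2(\one+2^{-r-1}\ell)=0 .
\]
In the state $P^\theta$, write $\ell_p=(\dg_p^\theta,0)$. The slack is $\hat\beta$ of
\[
\one+(\one+2^{-r}\ell_r)+\Big(2\cdot\one+2^r\sum_{p>r}4^{-p}\ell_p\Big)-2\Big(2\cdot\one+2^{r-1}\sum_{p\ge r}4^{-p}\ell_p\Big)=0 .
\]

In the state $Q$, with counter $r\ge1$, let $\theta=\theta_r$. Let $\theta^0$ and $\theta^1$ be the values of $\theta_{r-1}$ in the two predecessors. The multiples of $\hat\beta(\one)$ cancel, and the slack is
\[
2^{-r}\Big[\,w|\theta|+w_+\big(|\tau_r-\theta|^2-2|\tau_{r-1}-\theta^0|^2-2|\tau_{r-1}-\theta^1|^2\big)\Big].
\]
Consider the $i$th coordinate, and put $a=\tau_{r-1,i}$. If $\theta_i=1$, then $\{\theta_i^0,\theta_i^1\}=\{0,1\}$ by \eqref{e.rule}. Its contribution to the bracket is
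\[
w+w_+\big((1-2a)^2-2a^2-2(1-a)^2\big)=w-w_+\in[-|w|,0].
\]
If $\theta_i=0$, then $\theta_i^0=\theta_i^1=h_{r-1,i}$, and its contribution is
\[
4w_+\big(\min\{a,1-a\}^2-(a-h_{r-1,i})^2\big)\in[-4|w|,0].
\]
So the slack lies in $[-2m|w|,0]$, which is contained in $[-\frac12,0]$ by \eqref{e.small}.

Finally, in the state $I^\theta$ there are no incoming edges, and the slack is
\[
\hat\beta\big((c(\theta)-4)\one+2\cdot\one+(A(\theta),0)+2\cdot\one\big)+w_+|\tau-\theta|^2=\Phi(\theta)+w_+|\tau-\theta|^2 .
\]
This is at least $\Phi(\theta)-\Phi(\tau)$, which is at least $-\frac12$ by \eqref{e.small}. If $w\le0$, it equals $\Phi(\theta)\le0$. If $w>0$, then, since the quadratic part of $\Phi$ is $-w|t|^2$, it equals $\nabla\Phi(\tau)\cdot(\theta-\tau)$. This is nonpositive because $\tau$ maximizes $\Phi$ on the cube.

The network is therefore $B$-calibrated, and Proposition \ref{p.machine} is proved. \qed

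\appendix

\section{Proof of Lemma \ref{l.thick}}\label{s.thick}

\noindent\textbf{Step 1: Immersions with trivial normal bundle.}
By Serre's theorem \cite{Se}, the Hurewicz map from the stable cohomotopy group $\pi^q_s(M)$ to $H^q(M;\Z)$ is a rational isomorphism. So, after multiplication by a positive integer, the Poincar\'e dual of each $a_v$ comes from $\pi_s^q(M)$. The Pontryagin--Thom construction gives a closed $k$-manifold $\Sigma_v\subset M\times\R^j$, with framed normal bundle, whose projection to $M$ represents $a_v$. By framed $0$-surgeries we may take $\Sigma_v$ connected and nonempty.

The framing shows that $T\Sigma_v\oplus\R^q$ is stably isomorphic to the pullback of $TM$. These bundles have rank $n>k$, so they are isomorphic. By Hirsch's theorem \cite{Hi}, the projection is homotopic to an immersion with trivial normal bundle. After a small perturbation, the union $\iota:\Sigma\to M$ of these immersions has normal crossings. That is, the conormal spaces of the sheets through any point are linearly independent.

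\medskip
\noindent\textbf{Step 2: Thickening.}
Extend $\iota$ to an orientation-preserving local diffeomorphism $f_0:\Sigma\times B_\delta\to M$, where $B_\delta\subset\R^q$ is a ball. Let $\pi$ be the projection to $B_\delta$. If $\delta$ is small, then $f_0$ is injective on all balls of some fixed radius. By compactness, the maps $\pi\circ f_0^{-1}$, one for each local inverse at a given point, then form a submersion together.

Hence there are vector fields $V_1,\dots,V_q$ on $\Sigma\times B_\delta$ with the following two properties. First, $d\pi(V_a)=e_a$. Second, $df_0(V_a(p))\in df_0(E_{p'})$ whenever $p'\in\Sigma\times\overline{B}_{\delta/2}$, $p'\ne p$ and $f_0(p')=f_0(p)$. Indeed, such fields exist locally and the conditions are affine, so a partition of unity applies.

For $|y|<\ep$, let $\psi(p,y)$ be the image of $(p,0)$ under the time-one flow of $\sum y_aV_a$. Then $\pi\circ\psi=\pi$. For small $\ep$, the map $\psi$ is a diffeomorphism of $\Sigma\times B_\ep$ which preserves $E$. Let $f=f_0\circ\psi$.

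Suppose that $f(p,y)=f(p')$ with $p'\ne(p,y)$. The disc $f(\{p\}\times B_\ep)$ has diameter $O(\ep)$. So it lies in the domain of the local inverse of $f_0$ through $\psi(p')$. By the choice of the $V_a$, the corresponding map $\pi\circ f_0^{-1}$ is constant along every ray of this disc, and hence on the whole disc. This proves the inclusion in (a).

Choose closed discs $\Delta_v\subset\Sigma_v$ containing no multiple point of $\iota$. The rest of (a) then holds for small $\ep$.

\medskip
\noindent\textbf{Step 3: The forms.}
Pick points $p_v$ in the interior of $\Delta_v$, and forms $\nu_v$ supported in that interior away from $p_v$. Since $q\ge2$ and $M$ is connected, there is an embedded tree $\Gamma\subset M$ which meets $\iota(\Sigma)$ exactly in the points $\iota(p_v)$.

The set $G=\iota(\Sigma)\cup\Gamma$ is a finite $k$-dimensional complex. The multiple points have codimension at least two in $\Sigma$, and $k\ge2$. So every real $k$-cycle in $G$ is a combination of the $\iota(\Sigma_v)$.

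For small $\ep$, define a closed form $\Upsilon_\beta$ near $G$ to be $\langle\beta,a_v\rangle\nu_v$ on $f(\Delta_v\times B_\ep)$ and zero elsewhere. It vanishes near $\Gamma$. If $\omega$ is a closed form representing $\beta$, then $\omega-\Upsilon_\beta$ has zero periods on $G$. So it is exact on a neighborhood of $G$. Subtracting from $\omega$ the differential of a cut-off primitive gives a representative $\omega_\beta^0$ which equals $\Upsilon_\beta$ near $G$. We do this for a basis of $H^k_{\mathrm{dR}}(M)$ and extend linearly.

Let $O$ be a small connected open neighborhood of $\Gamma$ on which all $\omega^0_\beta$ vanish. We take it so small that $\overline O$ meets $\iota(\Sigma)$ only in the images of the sets $\operatorname{int}\Delta_v\setminus\supp\nu_v$. Let $\Delta'_v$ be a closed disc around $p_v$ with $\iota(\Delta_v')\subset O$. After decreasing $\ep$ once more, (b) and (c) hold. It remains only to identify $B_\ep$ with $\R^q$ by an orientation-preserving diffeomorphism. \qed

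\end{document}
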